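# Soliton resolution for the one-dimensional Gross–Pitaevskii equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy solution of the defocusing cubic NLS equation with nonzero background resolves into dark solitons and radiation, with an error tending to zero in the energy norm on the whole line. There is no smallness, weighted decay or spectral hypothesis, and infinitely many solitons are allowed. The soliton speeds and the amplitude and wave number of the radiation are given explicitly by the spectral data.

## 1. Introduction

We consider
$$iq_t+q_{xx}-2(|q|^2-1)q=0,\qquad q(\cdot,0)=q_0,\tag{1.1}$$
with energy
$$E(q)=\int_{\mathbb R}\mathfrak e\,dx,\qquad \mathfrak e=|q_x|^2+(|q|^2-1)^2 .$$
If $E(q_0)<\infty$, there is a unique solution $q\in q_0+C(\mathbb R;H^1)$, and $E$ is conserved [Ga, Ge]. The dark solitons are $S_\lambda(x-2\lambda t)$, where
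$$S_\lambda(x)=\lambda-i\kappa\tanh\kappa x,\qquad |\lambda|<1,\quad \kappa=\sqrt{1-\lambda^2},\quad E(S_\lambda)=\tfrac83\kappa^3 .$$
The soliton resolution conjecture asserts that every finite-energy solution splits into such solitons and dispersive radiation.

### Previous results

*Large data with weighted decay.* Vartanian [V] obtained long-time asymptotics for data approaching the background at Schwartz rate. For $q_0\in\tanh x+H^{4,4}$, Cuccagna and Jenkins [CJ] treated closed subsectors of $|x|<2t$. Wang and Fan treated the region $|x|>2t$, $x/t=O(1)$ in [WF1], and Painlevé transition regions in [WF2]. These Riemann–Hilbert arguments need a regular reflection coefficient and finitely many eigenvalues.

*The energy space, near solitons.* Béthuel, Gravejat and Smets [BGS] and Gravejat and Smets [GS] proved asymptotic stability of a single soliton, in the sense of weak convergence in its moving frame; see also [KM]. Holmer and Malik [HM] recently obtained strong local convergence near a gray soliton. Their §1.1 surveys the field, including Berthoumieu's work on well-prepared chains. These results are perturbative and do not give the asymptotics of the radiation.

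*Related problems.* Gassot, Gérard and Miller [GGM] proved soliton resolution for the Benjamin–Ono equation with weighted data. For the defocusing NLS equation with zero background, which has no solitons, Chen [Ch] proved a generalized form of modified scattering and the failure of modified scattering with a fixed profile.

To my knowledge, no asymptotic description of general finite-energy solutions of (1.1) was known.

### The result

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and let
$$L=i\sigma_3\partial_x+Q,\qquad Q=\begin{pmatrix}0&\bar q\\ q&0\end{pmatrix}.$$
Let $(\lambda_j)_{j=1}^N$, $0\le N\le\infty$, be the eigenvalues of $L$ in $(-1,1)$ at $t=0$. Put $\kappa_j=(1-\lambda_j^2)^{1/2}$.

For $\lambda\in\mathbb C^+$, let $\psi^\pm$ be the Weyl solutions of $L\psi=\lambda\psi$, square integrable at $\pm\infty$. The functions
$$f=\psi_1^+/\psi_2^+,\qquad g=\psi_2^-/\psi_1^-$$
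are analytic in $\lambda$ and have modulus less than $1$. Let $f_0,g_0$ be their values at $x=t=0$. Using nontangential boundary values, define for a.e. real $\lambda$ with $|\lambda|>1$
$$\tau=\frac{(1-|f_0|^2)(1-|g_0|^2)}{|1-f_0g_0|^2}\in[0,1],\qquad \nu=-\frac1{2\pi}\log\tau .$$
For rapidly decaying data, $\tau=1-|r|^2$, where $r$ is the reflection coefficient.

Let $\zeta=\sqrt{\lambda^2-1}$ be the branch on $\overline{\mathbb C^+}$ with $\zeta\sim\lambda$ at infinity. The group velocity $v(\lambda)=4\lambda-2/\lambda$ maps $\mathbb R\setminus[-1,1]$ diffeomorphically onto $\mathbb R\setminus[-2,2]$. For $v=x/t$ with $|v|>2$, and $\lambda=\lambda(v)$, put
$$\mathcal A(v)=\Big(\frac{\lambda\zeta\,\nu(\lambda)}{2\lambda^2+1}\Big)^{1/2},\qquad \mathcal E(v)=4\lambda^2\mathcal A^2=\frac{8\lambda\zeta\,\nu(\lambda)}{v'(\lambda)},\qquad \Theta_0(x,t)=\frac{4t\zeta^3}{\lambda}.$$
All three are set equal to $0$ for $|v|\le2$.

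**Theorem 1.1.** *Let $E(q_0)<\infty$. Fix any function $\ell(t)\to\infty$ with $\ell(t)=o(\sqrt t)$. The following hold, with all limits taken as $t\to+\infty$.*

**(a)** *The energy splits exactly:*
$$E(q_0)=\tfrac83\sum_j\kappa_j^3+\int\mathcal E(v)\,dv.$$

**(b)** *For each $j$ there are a $C^1$ curve $x_j(t)=2\lambda_jt+O(\sqrt t)$, with $x_j'(t)\to2\lambda_j$, and real phases $\alpha_j(t)$, such that*
$$e^{-i\alpha_j(t)}q(x_j(t)+\cdot\,,t)\to S_{\lambda_j}\quad\text{in }H^1_{\rm loc}.$$

**(c)** *There are integers $N(t)\nearrow N$ and finite-energy functions $q^{\rm rad}(t)$ such that*
$$\Big\|\,q(t)-q^{\rm rad}(t)\prod_{j\le N(t)}S_{\lambda_j}(\cdot-x_j(t))\Big\|_{H^1(\mathbb R)}\to0,\qquad \big\||q^{\rm rad}(t)|-1\big\|_{L^\infty}\to0 .$$
*Moreover, there is a real phase $\Theta=\Theta_0+\vartheta$, with $|\vartheta_x|\le\pi/\ell(t)$, such that*
$$\begin{aligned}|q^{\rm rad}|^2-1&=2t^{-1/2}\mathcal A\cos\Theta+o_{L^2(\mathbb R)}(1),\\ \overline{q^{\rm rad}}\,\partial_xq^{\rm rad}&=2t^{-1/2}\mathcal A\,(i\lambda\cos\Theta-\zeta\sin\Theta)+o_{L^2(\mathbb R)}(1).\end{aligned}\tag{1.2}$$
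*Here $\mathcal A,\lambda,\zeta$ are evaluated at $v=x/t$.*

The left sides of (1.2) determine $q^{\rm rad}$ up to a constant phase. The right sides describe a modulated wave train of the equation linearized at $q=1$. The theorem gives no rate. The modulations $x_j-2\lambda_jt$ and $\vartheta$ are constructed from the solution and are not expressed through spectral data. Negative times follow from the symmetry $q\mapsto\bar q(x,-t)$.

**Corollary 1.2.** *For every finite-energy solution, as $t\to\infty$,*
$$t\,\mathfrak e(tv,t)\,dv\ \rightharpoonup\ \sum_j\tfrac83\kappa_j^3\,\delta_{2\lambda_j}+\mathcal E(v)\,dv$$
*weakly as finite measures. If some function $X(t)$ satisfies*
$$\lim_{R\to\infty}\limsup_{t\to\infty}\int_{|x-X(t)|>R}\mathfrak e\,dx=0,$$
*then $q$ is constant or, up to phase and translation, a single soliton.*

In particular, no energy concentrates on the sound lines $x=\pm2t$.

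The theorem also gives asymptotic stability of every dark multi-soliton, including those containing a black soliton. A small $H^1$ perturbation moves the original eigenvalues only slightly. By (a), all new solitons and the radiation then have small total energy.

### Method

We bound from below the energy near each soliton, and the energy in a window of length $\sqrt t$ on almost every supersonic ray. By (a), these lower bounds add up to the total energy. All of them are therefore attained, and the equality cases identify the solution. A similar passage from weak limits to strong convergence, through a Plancherel identity, is used in [GGM].

Part (a) extends the matrix Zakharov–Faddeev trace formula [LW] to $L^2$ potentials, by the sum-rule method of Deift–Killip [DK] and Killip–Simon [KS]. Related trace formulas for (1.1) are in [KL].

The main new step is in §5. We rescale the spectral parameter at a Lebesgue point of $\nu$ and show that the fundamental solution of the Lax pair forms a normal family of entire functions. Every limit solves the parabolic cylinder system of Its and Deift–Zhou [I, DZ]. No inverse scattering is used. Rescaling at a point where a Weyl function has a nontangential limit also underlies [ELS].

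Constants $C$ may depend on $q_0$ and on fixed parameters, but never on $t$. We use two consequences of the subharmonicity of $\log\|F\|$ for holomorphic $F$.

- **(S1)** A family with $\log^+\|F\|$ bounded in $L^1_{\rm loc}(\mathbb C)$ is locally bounded.
- **(S2)** If $\|F(w)\|\le B|\operatorname{Im}w|^{-2}$ on a disc, then $\|F\|\le CB$ at its center, with $C$ depending only on the radius.

## 2. The Lax pair at finite energy

Put $\eta=|q|^2-1$ and $P=i\sigma_3Q=P^*$. Conservation of energy bounds $q$ in $L^\infty$ and $\eta$ in $H^1$. Let
$$U=-i\lambda\sigma_3+P,\qquad V=-2\lambda U+i\eta\sigma_3+Q_x .$$
Then $L\psi=\lambda\psi$ is equivalent to $\psi_x=U\psi$. Also
$$U_t-V_x+[U,V]=P_t-Q_{xx}+2\eta Q,$$
which vanishes by (1.1). Squaring $L$ gives
$$L^2-1=-\partial_x^2+W,\qquad W=\eta I+P_x=W^*,\qquad \operatorname{tr}W^2=2\mathfrak e.\tag{2.1}$$
Since $W\in L^2$, the spectrum of $L$ in $(-1,1)$ is discrete. The eigenvalues are simple because Wronskians are constant.

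Solutions of $\psi_x=U\psi$ satisfy $\partial_x(|\psi_1|^2-|\psi_2|^2)=2\operatorname{Im}\lambda\,|\psi|^2$. Hence, if $\psi$ is square integrable at $+\infty$,
$$|\psi_2(x)|^2-|\psi_1(x)|^2=2\operatorname{Im}\lambda\int_x^\infty|\psi|^2 .\tag{2.2}$$

**Lemma 2.1.** *There is a continuous matrix $M(x,t;\lambda)$, entire in $\lambda$, with $M(0,0;\lambda)=I$, $M_x=UM$ and $M_t=VM$. The last equation holds in integrated form for every $x$. Moreover, $\det M=1$ and $M(\bar\lambda)=\sigma_1\overline{M(\lambda)}\sigma_1$, so $M\in SU(1,1)$ for real $\lambda$. For $\psi=M\psi^0$ with $\psi^0\in\mathbb C^2$ and bounded $t$, the quantities $|\psi(x,t)|$ and $|\psi(x,0)|$ are comparable uniformly in $x$.*

*Proof.* The function $q_x$ solves a linear Schrödinger equation with source $2(\eta q)_x\in L_t^\infty L_x^2$. By Strichartz estimates, $q_x\in L^4_{\rm loc}(\mathbb R;C_0(\mathbb R))$.

Mollify $q$ in $x$ at scale $\delta$ and form $U^\delta,V^\delta$. Then $U^\delta\to U$ uniformly, $V^\delta\to V$ in $L^1_{t,\rm loc}L^\infty_x$, and
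$$Z^\delta=U^\delta_t-V^\delta_x+[U^\delta,V^\delta]\to0$$
uniformly. Define $M^\delta$ by solving the $t$-equation on $x=0$ and then the $x$-equation. The defect $D=M_t^\delta-V^\delta M^\delta$ vanishes at $x=0$ and solves $D_x=U^\delta D+Z^\delta M^\delta$. So it tends to $0$ locally uniformly.

Gronwall's inequality gives the convergence of $M^\delta$ and the last assertion. The algebraic properties follow from those of $U$ and $V$. ∎

Thus the $\lambda_j$ do not depend on $t$, and $M$ propagates Weyl solutions. For $\lambda\in\mathbb C^+$, with $f,g$ evaluated at $(x,t)$, there are nonzero scalars $a,b$ such that
$$M\binom{f_0}{1}=a\binom f1,\qquad M\binom1{g_0}=b\binom1g,\qquad ab\,(1-fg)=1-f_0g_0 .\tag{2.3}$$
Put $\theta=\zeta\,(x-2\lambda t)$ and $z=\lambda+\zeta$. On $\overline{\mathbb C^+}$ we have $z^{-1}=\lambda-\zeta$, $|z|\ge1$ and $\operatorname{Im}\zeta\ge\operatorname{Im}\lambda$.

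**Lemma 2.2.** *Let $\lambda$ lie in a bounded subset of $\mathbb C^+\cup(-1,1)$, and let $\psi=M\psi^0\ne0$. Suppose that $\int_x^\infty|\psi|^2\le K|\psi_2(x,t)|^2$ for $x\ge X(t)$, where $X=-\infty$ is allowed. Then $B=\log|\psi_2|+\operatorname{Im}\theta$ satisfies*
$$\|B_x\|_{L^2(X(t),\infty)},\ \|B_t\|_{L^2(X(t),\infty)}\le C\big(1+\sqrt{K/\operatorname{Im}\zeta}\big).$$
*The first bound holds for every $t$, and the second for a.e. $t$.*

*Proof.* The function $h=\psi_1-\bar q\psi_2/z$ solves
$$h_x=-i\zeta h+(i\eta\psi_1-\bar q_x\psi_2)/z .$$
Integrating from $+\infty$ and using Cauchy–Schwarz gives
$$|h(x)|^2\le\int_x^\infty|\psi|^2\cdot\int_x^\infty e^{-2\operatorname{Im}\zeta\,(y-x)}\,\mathfrak e(y)\,dy .$$
So $f=\psi_1/\psi_2$ satisfies $\|f-\bar q/z\|^2_{L^2(X,\infty)}\le KE/(2\operatorname{Im}\zeta)$. Also $|f|\le1$ by (2.2). The claim now follows from the identities
$$\begin{aligned}\partial_x(\log\psi_2-i\theta)&=-iq(f-\bar q/z)-i\eta/z,\\ \partial_t(\log\psi_2-i\theta)&=-2\lambda\,\partial_x(\log\psi_2-i\theta)-i\eta+q_xf.\qquad∎\end{aligned}$$

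**Lemma 2.3.** *For $\lambda$ in a bounded subset of $\mathbb C^+$, $t\ge1$ and $|x|\le C_0t$,*
$$\big|\log|a/b|+2\operatorname{Im}\theta\big|\le C\sqrt t/\operatorname{Im}\lambda .$$

*Proof.* By (2.2), Lemma 2.2 applies to $B=\log|a|+\operatorname{Im}\theta$, with $K=(2\operatorname{Im}\lambda)^{-1}$ and $X=-\infty$. We have $B(0,0)=0$.

Integrate $dB$ along $(0,0)\to(x',0)\to(x',t)\to(x,t)$, and average over $x'\in(0,t)$. By Cauchy–Schwarz in the space variable, each leg contributes at most $C\sqrt t/\operatorname{Im}\lambda$.

The same argument bounds $\log|b|-\operatorname{Im}\theta$, with the two components and the two half-lines interchanged. ∎

## 3. The sum rule

In this section $W$ is any Hermitian $2\times2$ matrix function with $\|W\|^2=\int\operatorname{tr}W^2<\infty$. Let $-\kappa_j^2$ be the negative eigenvalues of $H=-\partial_x^2+W$, counted with multiplicity. Write $Z=k^2$ with $\operatorname{Im}k>0$.

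For $Z\in\mathbb C^+$, let $\Psi_\pm$ be the $2\times2$ Weyl solutions of $H\Psi=Z\Psi$. Put $m_\pm=\pm\Psi_\pm'\Psi_\pm^{-1}(x_0)$. These are matrix Herglotz functions of $Z$. Taking boundary values at a.e. $s>0$, define
$$\Sigma_W(s)=\log\frac{|\det(m_++m_-)|^2}{\det(2\operatorname{Im}m_+)\det(2\operatorname{Im}m_-)}
=\log\frac{\Big|\det\begin{pmatrix}\Psi_-&\Psi_+\\\Psi_-'&\Psi_+'\end{pmatrix}\Big|^2}{\prod_\pm\det\big(2\operatorname{Im}(\Psi_\pm^*\Psi_\pm')\big)} .\tag{3.1}$$
The second form shows that $\Sigma_W$ does not depend on $x_0$ or on the normalization of $\Psi_\pm$. Moreover $\Sigma_W\ge0$, because
$$|\det(m_++m_-)|\ge\det\operatorname{Im}(m_++m_-)\ge4(\det\operatorname{Im}m_+\det\operatorname{Im}m_-)^{1/2}.$$

**Proposition 3.1.**
$$\tfrac18\|W\|^2=\tfrac23\sum_j\kappa_j^3+\frac1{2\pi}\int_0^\infty\sqrt s\,\Sigma_W(s)\,ds.$$

*Proof.* **Step 1: the determinant.** The operator $\mathsf K=W(-\partial_x^2-k^2)^{-1}$ is Hilbert–Schmidt. The function $d_W(k)=\det_2(1+\mathsf K)$ is analytic in $k$ and continuous in $W\in L^2$. Its zeros are the $i\kappa_j$, with multiplicity. Put
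$$F_W(Z)=ik\log d_W(k),$$
with the branch for which $\log d_W\to0$ as $Z\to-\infty$.

At $k=i\sigma$ we have $\|\mathsf K\|_{\rm HS}^2=\|W\|^2/(4\sigma^3)$. As $\sigma\to\infty$,
$$\operatorname{tr}\mathsf K^2=\frac1{4\sigma^2}\iint e^{-2\sigma|x-y|}\operatorname{tr}\big(W(x)W(y)\big)\,dx\,dy=\frac{\|W\|^2+o(1)}{4\sigma^3}.$$
Since $\log d_W=-\frac12\operatorname{tr}\mathsf K^2+O(\|\mathsf K\|_{\rm HS}^3)$, we obtain
$$\sigma^2F_W(-\sigma^2)\to\|W\|^2/8.\tag{3.2}$$
The function $d_W$ is real on the imaginary axis. So for $s<0$ not an eigenvalue,
$$\operatorname{Im}F_W(s+i0)=\pi\sqrt{|s|}\ \#\{j:-\kappa_j^2<s\}.\tag{3.3}$$

**Step 2: a positive measure.** Suppose first that $W$ has compact support. Take $\Psi_\pm=e^{\pm ikx}I$ near $\pm\infty$, and write $\Psi_+=A(k)e^{ikx}+A_1(k)e^{-ikx}$ near $-\infty$.

The Volterra equation shows that $A$ is analytic on $\mathbb C\setminus\{0\}$, with at most a pole at $0$. It also gives
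$$A=I+\frac i{2k}\int W+O(k^{-2})$$
for large $k$ with $\operatorname{Im}k\ge0$. The matrix Jost–Pais formula [CGPST] states that $\det(1+\mathsf K)=\det A$, that is,
$$d_W=\det A\cdot\exp\Big(-\frac i{2k}\int\operatorname{tr}W\Big).$$
Evaluating the $4\times4$ determinant in (3.1) near $-\infty$ gives
$$(2ik)^2\det A=\det\Psi_-(x_0)\,\det\Psi_+(x_0)\,\det(m_++m_-).\tag{3.4}$$

For real $k$, $\operatorname{Im}(\Psi_\pm^*\Psi_\pm')=\pm kI$, so $\Sigma_W=2\log|\det A|$. Hence
$$\operatorname{Im}F_W(s+i0)=\tfrac12\sqrt s\,\Sigma_W(s)\ge0\qquad(s>0).\tag{3.5}$$
The function $F_W$ is bounded near $0$ and near $\infty$. Its imaginary part is bounded near each of the finitely many eigenvalues. So $\operatorname{Im}F_W$ is bounded on $\mathbb C^+$, and it is nonnegative by (3.3) and (3.5).

For general $W$, put $W_n=W1_{[-n,n]}$. Then $F_{W_n}\to F_W$ locally uniformly, so again $\operatorname{Im}F_W\ge0$ on $\mathbb C^+$. The function $F_W$ is real near $-\infty$, so (3.2) gives
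$$F_W(Z)=\int\frac{d\mu_W(s)}{s-Z},\qquad \mu_W\ge0,\qquad\mu_W(\mathbb R)=\tfrac18\|W\|^2.\tag{3.6}$$
Moreover, $\mu_{W_n}\to\mu_W$ vaguely. For compactly supported $W$, the measure $\mu_W$ is absolutely continuous.

**Step 3: splitting.** Let $W_\pm=W1_{\{\pm(x-x_0)>0\}}$. Applying (3.4) to $W$, $W_-$ and $W_+$ gives
$$d_W=d_{W_-}d_{W_+}Y,\qquad Y=\frac{(2ik)^2\det(m_++m_-)}{\det(m_++ik)\det(m_-+ik)}.\tag{3.7}$$
This holds first for compact support. It then holds for all $W\in L^2$, since the determinants and Weyl functions of $W_n$ converge.

Each factor of $Y$ is the determinant of a matrix with positive imaginary part. So $\log Y$ has bounded imaginary part on $\mathbb C^+$. By the M. Riesz theorem, $\log Y(\cdot+i\delta)$ converges in $L^2_{\rm loc}(\mathbb R)$ as $\delta\to0$.

Therefore $\mu_W-\mu_{W_-}-\mu_{W_+}$ is absolutely continuous on $\mathbb R$, with density $\pi^{-1}\sqrt s\log|Y|$ on $s>0$. From (3.1) and (3.7) we also have
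$$\Sigma_W=\Sigma_{W_-}+\Sigma_{W_+}+2\log|Y|.\tag{3.8}$$
Now split at $-n$ and at $n$. By (3.6), the singular part of $\mu_W$ has mass at most $\frac18\|W-W_n\|^2$. So $\mu_W$ is absolutely continuous.

**Step 4: semicontinuity.** Suppose that positive matrix measures $\rho_n$ converge vaguely to $\rho$. Let $I$ be a compact interval whose endpoints are not atoms of $\rho$. Then the densities of the absolutely continuous parts satisfy
$$\limsup_n\int_I\log\det\rho_n'\le\int_I\log\det\rho' .$$
To see this, partition $I$ into intervals $J$ whose endpoints are not atoms. By Jensen's inequality, the left side is at most $\sum_J|J|\log\det(\rho(J)/|J|)$. Refine the partition, and use Lebesgue differentiation and Fatou's lemma. The positive parts are uniformly integrable, because the averages $\rho(J)/|J|$ are bounded in $L^1$.

Apply this to the Herglotz measures of the functions $m_\pm$ for $W_n$. The functions $\log\det(m_++m_-)$ for $W_n$ converge in $\mathbb C^+$ and have uniformly bounded imaginary parts. So their boundary values converge weakly in $L^2_{\rm loc}$. With (3.5), we obtain for such intervals $I\subset(0,\infty)$
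$$\int_I\Sigma_W\le\liminf_n\int_I\Sigma_{W_n}=2\pi\int_Is^{-1/2}\,d\mu_W .$$
Thus $\Delta_W=\mu_W'-\frac{\sqrt s}{2\pi}\Sigma_W$ satisfies $0\le\Delta_W\le\mu_W'$ a.e. on $(0,\infty)$.

**Step 5: equality.** By Step 3, $\Delta_W=\Delta_{W_-}+\Delta_{W_+}$. By (3.5), $\Delta_{W_n}=0$. Splitting at $\pm n$ gives
$$\int\Delta_W\le\tfrac18\|W-W_n\|^2\to0 .$$
So $\Delta_W=0$. By (3.3), $\mu_W((-\infty,0])=\frac23\sum\kappa_j^3$. The proposition follows from (3.6). ∎

**Proof of Theorem 1.1(a).** Take $W$ as in (2.1) at $t=0$, and let $\lambda=\sqrt{1+Z}$. Solutions of $H\psi=Z\psi$ are sums $\psi=\phi+\chi$ with $L\phi=\lambda\phi$ and $L\chi=-\lambda\chi$. The linear map $(\phi,\chi)(0)\mapsto(\psi,\psi')(0)$ has determinant of modulus $4|\lambda|^2$. For real $\lambda$,
$$\operatorname{Im}(\psi^*\psi')=-\lambda(\phi^*\sigma_3\phi-\chi^*\sigma_3\chi).$$

As columns of $\Psi_\pm$, take $\psi^\pm(\lambda)$ and $\sigma_1\overline{\psi^\pm(-\bar\lambda)}$, normalized by $\psi^+(0)=(f_0,1)^T$ and $\psi^-(0)=(1,g_0)^T$. The numerator in the second form of (3.1) is then
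$$16\lambda^4\prod_\pm|1-f_0g_0|^2(\pm\lambda),$$
and the denominator is
$$16\lambda^4\prod_\pm\big[(1-|f_0|^2)(1-|g_0|^2)\big](\pm\lambda).$$
So $\Sigma_W(\lambda^2-1)=2\pi(\nu(\lambda)+\nu(-\lambda))$. Since $\|W\|^2=2E$, Proposition 3.1 becomes
$$E=\tfrac83\sum_j\kappa_j^3+8\int_{|\lambda|>1}\lambda\zeta\,\nu\,d\lambda .$$
This is (a). ∎

In particular, $\nu$ is locally integrable on $\{|\lambda|>1\}$.

## 4. The solitons

**Lemma 4.1.** *Let $\lambda=\lambda_j$, and let $\psi=M\psi^0$ be the corresponding eigenfunction, normalized in $L^2$ at $t=0$. Put $n=|\psi|^2$ and $x_j(t)=\int xn\,dx$. Then $\int n\,dx=1$ for all $t$, and*
$$n\le Ce^{-|x-x_j(t)|/C},\qquad x_j'=4\lambda-2\int\psi^*Q\psi\,dx,\qquad x_j(t)=2\lambda t+O(\sqrt t).$$

*Proof.* The Lax equations give
$$n_x=2\psi^*P\psi,\qquad n_t=-2\lambda n_x+2\psi^*Q_x\psi,\qquad(\psi^*Q\psi)_x=\psi^*Q_x\psi+\lambda n_x .$$
Hence $|n_x|\le Cn$ and
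$$n_t+(4\lambda n-2\psi^*Q\psi)_x=0 .\tag{4.1}$$
In particular, $\int n\,dx=1$.

Let $\delta>0$ be the distance from $\lambda$ to $\{\pm1\}\cup\{\lambda_i:i\ne j\}$. It does not depend on $t$. For real bounded Lipschitz $\chi$, the spectral theorem gives
$$\int\chi'^2n=\|(L-\lambda)(\chi\psi)\|^2\ge\frac{\delta^2}2\iint(\chi(x)-\chi(y))^2n(x)n(y)\,dx\,dy .$$
Let $X(t)$ be the median of $n$, and let $x\ge X(t)$. Take $\chi$ increasing linearly from $0$ to $1$ on $[x,x+1]$ and constant elsewhere. This gives $\int_{x+1}^\infty n\le2\delta^{-2}\int_x^{x+1}n$. Together with $|n_x|\le Cn$, it yields
$$\int_x^\infty n\le Cn(x)\qquad(x\ge X(t)).\tag{4.2}$$
The symmetric bound holds for $x\le X(t)$.

These bounds and $|n_x|\le Cn$ imply uniform exponential decay of $n$ away from $X(t)$. They also imply $C^{-1}\le n(X(t))\le C$ and $|x_j-X|\le C$. The formula for $x_j'$ now follows from (4.1). In particular, $|X(t')|\le C_1t$ for $0\le t'\le t$ and $t\ge1$.

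By (2.2), $n=2|\psi_2|^2$. So by (4.2), Lemma 2.2 applies to $B=\log|\psi_2|+\kappa_j(x-2\lambda t)$. Integrate $dB$ along
$$(X(0),0)\to(x',0)\to(x',t)\to(X(t),t),$$
and average over $x'\in(C_1t,C_1t+t)$. This gives $B(X(t),t)=O(\sqrt t)$. Since $\log|\psi_2(X(t),t)|$ is bounded, the last claim follows. ∎

**Lemma 4.2.** *Suppose $\tilde q$ has finite energy, and its Lax operator has an eigenvalue $\lambda\in(-1,1)$ with normalized eigenfunction $\psi$. Then $E(\tilde q)\ge\frac83\kappa^3$. If equality holds, then $\tilde q=e^{i\alpha}S_\lambda(\cdot-x_0)$ with $x_0=\int x|\psi|^2$, and $\int\psi^*Q\psi=\lambda$.*

*Proof.* Let $T(x)=2\int_{-\infty}^x|\psi|^2-1$. By (2.1), $\int(|\psi'|^2+\psi^*W\psi)=-\kappa^2$. Integration by parts gives
$$\int|\psi'+\kappa T\psi|^2=\int|\psi'|^2-2\kappa\int|\psi|^4+\frac{\kappa^2}3 .$$
Therefore
$$\|W+4\kappa\psi\psi^*\|^2+8\kappa\|\psi'+\kappa T\psi\|_2^2=2E(\tilde q)-\tfrac{16}3\kappa^3 .$$
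This proves the inequality.

In the case of equality, $\psi'=-\kappa T\psi$. Then $T'=\kappa(1-T^2)$, so $T=\tanh\kappa(x-x_0)$. The ratio $\psi_2/\psi_1$ is constant, and by (2.2) it equals some $e^{i\alpha}$. The equation $\psi_2'=i\lambda\psi_2-i\tilde q\psi_1$ gives $\tilde q=e^{i\alpha}(\lambda-i\kappa T)$. Hence $\psi^*Q\psi=\lambda|\psi|^2$. ∎

## 5. The radiation

Call a real $\lambda_0$ with $|\lambda_0|>1$ *good* if:

- $f_0,g_0$ have nontangential limits $f_*,g_*$ at $\lambda_0$, of modulus less than $1$;
- $\lambda_0$ is a Lebesgue point of $\nu$, with $\nu(\lambda_0)$ computed from $f_*,g_*$.

By §3, almost every $\lambda_0$ is good. Fix a good $\lambda_0$, and put
$$\zeta_0=\zeta(\lambda_0),\qquad v_0=v(\lambda_0),\qquad\gamma=\lambda_0/\zeta_0>0,\qquad c=\gamma\,v'(\lambda_0)>0 .$$

### 5.1 Two lemmas

Let $I\subset\{|\lambda|>1\}$ be a compact real interval centered at $\lambda_0$, and let $D$ be the disc with diameter $I$. Let $h_0$ be the Poisson integral on $\mathbb C^+$ of $1_I\log(4/\tau)\in L^1$.

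**Lemma 5.1.** *For $t\ge1$, $|x|\le C_0t$ and $\lambda\in\mathbb C^+\cap\frac12D$,*
$$\big|\log|a/b|+2\operatorname{Im}\theta\big|\le h_0(\lambda)+C\sqrt t\,\operatorname{Im}\lambda .$$

*Proof.* Fix $(x,t)$. The function $u=\log|a/b|+2\operatorname{Im}\theta$ is harmonic on $\mathbb C^+$.

We have $a=M_{21}f_0+M_{22}$, and $|M_{22}|^2-|M_{21}|^2=1$ on $\mathbb R$. So $a$ is bounded above and below near $I$, and the same holds for $b$. Thus $u$ is bounded on $D\cap\mathbb C^+$, with a bound that may depend on $(x,t)$.

Since $M\in SU(1,1)$ on $\mathbb R$, almost everywhere on $I$ we have
$$|a|^2(1-|f|^2)=1-|f_0|^2,\qquad|b|^2(1-|g|^2)=1-|g_0|^2 .$$
Together with (2.3), these give
$$(1-|f|^2)(1-|g|^2)=\tau\,|1-fg|^2 .$$
Now $|1-fg|\ge\frac12\max(1-|f|^2,1-|g|^2)$. So the ratio $(1-|f|^2)/(1-|g|^2)$ lies in $[\tau/4,4/\tau]$, both at $(x,t)$ and at $(0,0)$. As $\theta$ is real on $I$, the boundary values of $u$ satisfy $|u|\le\log(4/\tau)$ a.e. on $I$.

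Let $u_0$ be the Poisson integral of $u1_I$. Then $|u_0|\le h_0\le C/\operatorname{Im}\lambda$. The bounded harmonic function $u_1=u-u_0$ vanishes a.e. on $I$, so it extends harmonically to $D$ by odd reflection.

By Lemma 2.3, $|u_1|\le C\sqrt t/|\operatorname{Im}\lambda|$ on $D$. Interior estimates then bound the holomorphic function $\partial_\lambda u_1$ by $C\sqrt t\,|\operatorname{Im}\lambda|^{-2}$ on $\frac34D$. By (S2), $|\nabla u_1|\le C\sqrt t$ on $\frac12D$. Hence $|u_1|\le C\sqrt t\,|\operatorname{Im}\lambda|$ there. ∎

The next lemma is the Landau–Zener formula in the form we need.

**Lemma 5.2.** *Let $\delta\in\mathbb R$, $\beta\in\mathbb C$ and $w_0=-\delta/c$. Let $\phi^\pm$ be nonzero solutions of*
$$\partial_w\phi=\begin{pmatrix}i(cw+\delta)&\bar\beta\\\beta&-i(cw+\delta)\end{pmatrix}\phi .$$
*Suppose $\phi^-\to0$ along the ray $w_0+e^{i\pi/4}\mathbb R_+$, and $\phi^+\to0$ along the ray $w_0+e^{3i\pi/4}\mathbb R_+$. Then at $w_0$ the ratios $f=\phi^+_1/\phi^+_2$ and $g=\phi_2^-/\phi_1^-$ satisfy*
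$$\frac{(1-|f|^2)(1-|g|^2)}{|1-fg|^2}=e^{-\pi|\beta|^2/c}.$$

*Proof.* If $\beta=0$, then $f=g=0$. Otherwise put $\xi=\sqrt{2c}\,(w-w_0)$, $\beta_1=\beta/\sqrt{2c}$ and $m=|\beta_1|^2$. Then
$$\phi_{\xi\xi}=\big(\tfrac i2\sigma_3-\tfrac14\xi^2+m\big)\phi .$$
The decay conditions show that, up to constants,
$$\phi_1^-=D_{-im}(e^{-i\pi/4}\xi),\qquad\phi_2^+=D_{im}(e^{-3i\pi/4}\xi),$$
where $D_\mu$ is the parabolic cylinder function. By [DLMF, §§5.4, 12.2],
$$\varrho:=\frac{D_{im}'(0)}{D_{im}(0)}=-\sqrt2\,\frac{\Gamma(\frac{1-im}2)}{\Gamma(-\frac{im}2)},\qquad|\varrho|^2=m\tanh\frac{\pi m}2 .$$
The system at $\xi=0$ gives $f=e^{-3i\pi/4}\varrho/\beta_1$ and $g=e^{-i\pi/4}\bar\varrho/\bar\beta_1$. Hence $|f|^2=|g|^2=-fg=\tanh(\pi m/2)$, and the quotient equals $e^{-2\pi m}$. ∎

### 5.2 The local limit

For a function $h(x,t)$, define the window average
$$\langle h\rangle_t(v)=t\int_0^1h(vt+y\sqrt t,\,t)\,dy .$$
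Let $t_n\to\infty$, and assume that $\langle\mathfrak e\rangle_{t_n}(v_0)$ is bounded. Write
$$\varepsilon=t_n^{-1/2},\qquad x=v_0t_n+y/\varepsilon,\qquad 0\le y\le1 .$$
The energy in this window is $O(\varepsilon)$, so $\eta\to0$ uniformly there by Sobolev embedding. We may therefore write $q=\rho e^{i\varphi}$ on the window. Define real functions of $y$ by
$$r_n=(\rho-1)/\varepsilon,\qquad p_n=\varphi_x/(2\varepsilon),\qquad s_n=\rho_x/\varepsilon=\varepsilon\,\partial_yr_n .$$
They are bounded in $L^2(0,1)$, and
$$\langle\mathfrak e\rangle_{t_n}(v_0)=\int_0^1(s_n^2+4p_n^2+4r_n^2)\,dy+o(1).\tag{5.1}$$
Pass to a subsequence along which, weakly in $L^2(0,1)$,
$$r_ne^{-2i\zeta_0x}\rightharpoonup\hat r,\qquad p_ne^{-2i\zeta_0x}\rightharpoonup\hat p,\qquad(\lambda_0p_n+r_n)/\zeta_0\rightharpoonup d .$$
Integration by parts gives $s_ne^{-2i\zeta_0x}\rightharpoonup2i\zeta_0\hat r$.

**Proposition 5.3.** *Almost everywhere on $(0,1)$,*
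$$4|\hat p+\lambda_0\hat r|^2=\mathcal E(v_0).$$

*Proof.* **Step 1: rescaling.** Choose $\chi\in\mathbb R$ with $\cosh2\chi=\lambda_0/\zeta_0$ and $\sinh2\chi=1/\zeta_0$. Set
$$\mathcal M_n(y,w)=G_n(y)\,M(x,t_n;\lambda_0+\varepsilon w),\qquad G_n=e^{i\zeta_0x\sigma_3}e^{-\chi\sigma_1}e^{i\varphi\sigma_3/2}.$$
The matrices $G_n^{\pm1}$ lie in $SU(1,1)$, are uniformly bounded, and do not depend on $w$.

The factor $e^{i\varphi\sigma_3/2}$ transforms $U$ into $-i(\lambda-\varphi_x/2)\sigma_3-\rho\sigma_2$. Also
$$e^{-\chi\sigma_1}\sigma_3e^{\chi\sigma_1}=\frac{\lambda_0\sigma_3+i\sigma_2}{\zeta_0},\qquad e^{-\chi\sigma_1}\sigma_2e^{\chi\sigma_1}=\frac{\lambda_0\sigma_2-i\sigma_3}{\zeta_0}.$$
Therefore $\partial_y\mathcal M_n=\mathcal U_n\mathcal M_n$, where
$$\mathcal U_n=-i\Big(\gamma w-\frac{\lambda_0p_n+r_n}{\zeta_0}\Big)\sigma_3+\frac{w-p_n-\lambda_0r_n}{\zeta_0}\begin{pmatrix}0&-ie^{2i\zeta_0x}\\ ie^{-2i\zeta_0x}&0\end{pmatrix}.$$
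These coefficients are bounded in $L^2(0,1)$, locally uniformly in $w$. They converge weakly to
$$\mathcal U=-i(\gamma w-d)\sigma_3+\begin{pmatrix}0&\bar u\\ u&0\end{pmatrix},\qquad u=-\frac i{\zeta_0}(\hat p+\lambda_0\hat r).$$
Since $\partial_\lambda\theta=(\lambda/\zeta)(x-v(\lambda)t)$, Taylor's formula gives, locally uniformly on $\overline{\mathbb C^+}$,
$$\operatorname{Im}\theta(\lambda_0+\varepsilon w)\to\operatorname{Im}(\gamma yw-cw^2/2).\tag{5.2}$$

**Step 2: compactness.** Consider $y=0$. The three functions
$$h_0,\qquad\log\frac2{|1-f_0g_0|},\qquad\log\frac2{|1-fg|},\tag{5.3}$$
evaluated at $\lambda_0+\varepsilon w$, are positive and harmonic in $w\in\mathbb C^+$. We claim that they are bounded at $w=i$, uniformly in $n$.

For the first two, this holds because $\lambda_0$ is good. For the third, Gronwall's inequality for $\mathcal U_n$ shows that at $w=i$ the values of $|\psi^+|$ across the window are uniformly comparable. The window has length $1/\varepsilon$, and $\operatorname{Im}\lambda=\varepsilon$. So (2.2) gives $1-|f|^2\ge1/C$, which proves the claim.

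By the Herglotz representation, the functions (5.3) are therefore bounded in $L^1$ on bounded subsets of $\mathbb C^+$. From (2.3),
$$\|M\|\le\frac{C\max(|a|,|b|)}{|1-f_0g_0|},\qquad 2\log\max(|a|,|b|)\le\big|\log|a/b|\big|+\log\frac2{|1-fg|}.$$
Combine these bounds with Lemma 5.1, (5.2), and the symmetry $\|M(\bar\lambda)\|=\|M(\lambda)\|$. It follows that $\log^+\|\mathcal M_n(0,\cdot)\|$ is bounded in $L^1_{\rm loc}(\mathbb C)$. By (S1), the entire functions $\mathcal M_n(0,\cdot)$ are locally bounded.

By Gronwall's inequality and the Arzelà–Ascoli theorem, a subsequence of $\mathcal M_n$ converges locally uniformly on $[0,1]\times\mathbb C$. The limit $\mathcal M$ is entire in $w$, has determinant $1$, lies in $SU(1,1)$ for real $w$, and solves $\mathcal M_y=\mathcal U\mathcal M$.

**Step 3: two limiting solutions.** Fix $y\in(0,1)$. Put
$$\phi^+=\mathcal M\binom{f_*}1,\qquad\phi^-=\mathcal M\binom1{g_*}.$$
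For $w\in\mathbb C^+$, these nonzero vectors are the limits of $aG_n(f,1)^T$ and $bG_n(1,g)^T$. Since $G_n\in SU(1,1)$, we can write
$$\phi^+=\tilde a\binom{\tilde f}1,\qquad\phi^-=\tilde b\binom1{\tilde g},\qquad|\tilde f|,|\tilde g|\le1 .$$
Taking determinants gives
$$\tilde a\tilde b\,(1-\tilde f\tilde g)=1-f_*g_*\ne0 .\tag{5.4}$$

At the Lebesgue point $\lambda_0$, we have $h_0(\lambda_0+\varepsilon w)\to\log(4/\tau(\lambda_0))$ for each $w\in\mathbb C^+$. So Lemma 5.1 and (5.2) give
$$\big|\log|\tilde a/\tilde b|-c\operatorname{Im}(w^2)\big|\le C(1+\operatorname{Im}w)\qquad\text{on all of }\mathbb C^+ .\tag{5.5}$$
We have $|\tilde f|,|\tilde g|\le1$ and $\operatorname{Re}(1-\tilde f\tilde g)>0$. The standard bounds for such functions give
$$|\tilde f_w|+|\tilde g_w|+|\partial_w\log(1-\tilde f\tilde g)|\le\frac C{\operatorname{Im}w},\qquad\frac1{|1-\tilde f\tilde g|}\le\frac{C(1+|w|)^2}{\operatorname{Im}w}.\tag{5.6}$$
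Apply the gradient estimate to the harmonic function in (5.5), and use (5.4) and (5.6). This gives
$$\big|\tilde b_w/\tilde b-icw\big|+\big|\tilde a_w/\tilde a+icw\big|\le C(1+1/\operatorname{Im}w).\tag{5.7}$$

Next we show that
$$\tilde f(i\sigma)\to0,\qquad\tilde g(i\sigma)\to0\qquad(\sigma\to+\infty).\tag{5.8}$$
At $w=i\sigma$ we have $\partial_y(|\phi_1^+|^2-|\phi_2^+|^2)=2\gamma\sigma|\phi^+|^2$. Since $|\phi_1^+|\le|\phi_2^+|$ on $[0,1]$, it follows that
$$\|\phi^+\|^2_{L^2(y,1)}\le|\phi_2^+(y)|^2/(2\gamma\sigma).$$
Integrate $\partial_y\phi_1^+=(\gamma\sigma+id)\phi_1^+ +\bar u\phi_2^+$ backwards from $y_1$ to $y$, and average over $y_1\in(y,1)$. We get
$$|\phi_1^+(y)|\le\big((1-y)^{-1/2}+\|u\|_2\big)\|\phi^+\|_{L^2(y,1)} .$$
Thus $\tilde f(i\sigma)=O(\sigma^{-1/2})$. The argument for $\tilde g$ is the same, on $(0,y)$.

**Step 4: a differential equation in $w$.** The function $\Lambda=\mathcal M_w\mathcal M^{-1}$ is entire in $w$. Because $f_*$ and $g_*$ are constants, on $\mathbb C^+$ we have
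$$\Lambda=\Phi_w\Phi^{-1}+\Phi\begin{pmatrix}\tilde b_w/\tilde b&0\\0&\tilde a_w/\tilde a\end{pmatrix}\Phi^{-1},\qquad\Phi=\begin{pmatrix}1&\tilde f\\\tilde g&1\end{pmatrix}.$$
By (5.6), (5.7) and the reflection symmetry,
$$\|\Lambda\|\le C(1+|w|)^4|\operatorname{Im}w|^{-2}\qquad\text{on }\mathbb C\setminus\mathbb R .$$
By (S2), $\Lambda$ has polynomial growth, so it is a polynomial.

By (5.7) and (5.8), $\Lambda=icw\sigma_3+o(|w|)$ along the positive imaginary axis. Also $\Lambda\in\mathfrak{su}(1,1)$ at $w=0$. Hence
$$\Lambda=i(cw+\delta(y))\sigma_3+\begin{pmatrix}0&\bar\beta(y)\\\beta(y)&0\end{pmatrix},\qquad\delta(y)\in\mathbb R .$$

By (5.4)–(5.6), $\phi^\pm$ satisfy the decay hypotheses of Lemma 5.2. Since $\mathcal M(y,w_0)\in SU(1,1)$, the quotient in that lemma equals the same quotient formed from $f_*,g_*$. That quotient is $\tau(\lambda_0)$. Therefore
$$|\beta(y)|^2=2c\,\nu(\lambda_0).$$

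Finally, $\Lambda$ is absolutely continuous in $y$, and $\Lambda_y=\mathcal U_w+[\mathcal U,\Lambda]$. The coefficient of $w$ in this identity gives $\gamma\beta+cu=0$ a.e. Hence
$$4|\hat p+\lambda_0\hat r|^2=4\zeta_0^2|u|^2=\frac{8\zeta_0^2\gamma^2\nu(\lambda_0)}c=\mathcal E(v_0).\qquad∎$$

### 5.3 The lower bound and its equality case

We now define $\vartheta$. Write $\ell=\ell(t)$. For $m\in\mathbb Z$, let $\vartheta(m\ell,t)$ be an argument of
$$\int_{m\ell}^{(m+1)\ell}\eta\,e^{-i\Theta_0}\,dx .$$
It is arbitrary if the integral vanishes. Choose the arguments so that consecutive values differ by at most $\pi$, and interpolate linearly in $x$. Then $|\vartheta_x|\le\pi/\ell$.

With $\Theta=\Theta_0+\vartheta$, put
$$\mathcal G[q]=(|q|^2-1,\ \bar qq_x),\qquad\mathcal R=2t^{-1/2}\mathcal A\,(\cos\Theta,\ i\lambda\cos\Theta-\zeta\sin\Theta).$$
Note that
$$|\mathcal G[q]|^2\le C\mathfrak e,\qquad|\mathcal R|^2\le2t^{-1}\mathcal E(x/t).\tag{5.9}$$

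**Proposition 5.4.** *For good $\lambda_0$,*
$$\liminf_{t\to\infty}\langle\mathfrak e\rangle_t(v_0)\ge\mathcal E(v_0).$$
*If $t_n\to\infty$ and $\langle\mathfrak e\rangle_{t_n}(v_0)\to\mathcal E(v_0)$, then $\langle|\mathcal G[q]-\mathcal R|^2\rangle_{t_n}(v_0)\to0$.*

*Proof.* It suffices to argue along subsequences as in §5.2. All norms below are in $L^2(0,1)$.

Write $r_n=2\operatorname{Re}(\hat re^{2i\zeta_0x})+r_n^\flat$, and decompose $p_n$ and $s_n$ in the same way. Weak convergence and the Riemann–Lebesgue lemma give
$$\|r_n\|^2=2\|\hat r\|^2+\|r_n^\flat\|^2+o(1),$$
and likewise for $p_n$ and $s_n$. Since $\zeta_0^2+1=\lambda_0^2$, formula (5.1) becomes
$$\langle\mathfrak e\rangle_{t_n}(v_0)=4\|\hat p+\lambda_0\hat r\|^2+4\|\hat p-\lambda_0\hat r\|^2+\|s_n^\flat\|^2+4\|p_n^\flat\|^2+4\|r_n^\flat\|^2+o(1).$$
By Proposition 5.3, the first term is $\mathcal E(v_0)$. This proves the lower bound.

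In the equality case, the remainders tend to $0$ and $\hat p=\lambda_0\hat r$. By Proposition 5.3, $2|\hat r|=\mathcal A(v_0)$ a.e. Setting $\Xi_n=2\hat re^{2i\zeta_0x}$, we obtain
$$\sqrt{t_n}\,\mathcal G[q]=2\big(\operatorname{Re}\Xi_n,\ i\lambda_0\operatorname{Re}\Xi_n-\zeta_0\operatorname{Im}\Xi_n\big)+o_{L^2}(1).$$
By the Lebesgue point property, $\mathcal A(v_0+\varepsilon y)\to\mathcal A(v_0)$ in $L^2$. It therefore remains to show that $\Xi_n-\mathcal A(v_0)e^{i\Theta}\to0$ in $L^2$. We may assume $\mathcal A(v_0)>0$.

The function $\Theta_0$ is the stationary value of $2\theta$ in $\lambda$, so $\partial_x\Theta_0=2\zeta$. By Taylor's formula, along a subsequence, $e^{i(2\zeta_0x-\Theta_0)}$ converges uniformly on the window to a unimodular function $h(y)$. Then
$$\sqrt{t_n}\,\eta\,e^{-i\Theta_0}=2\hat rh+2\overline{\hat r}\,h\,e^{-4i\zeta_0x}+o_{L^2}(1).$$
Average this over the cells $[m\ell,(m+1)\ell]$ contained in the window. Their length in $y$ tends to $0$, and their length in $x$ tends to $\infty$. Approximating $\hat r$ by continuous functions, we see that the resulting step functions converge to $2\hat rh$ in $L^2$.

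Hence the step function with values $e^{i\vartheta(m\ell)}$ converges in $L^2$ to $\hat rh/|\hat r|$. So does its translate by one cell. On each cell,
$$|e^{i\vartheta}-e^{i\vartheta(m\ell)}|\le|e^{i\vartheta((m+1)\ell)}-e^{i\vartheta(m\ell)}| .$$
Therefore $e^{i\vartheta}\to\hat rh/|\hat r|$ in $L^2$, which is the required statement. ∎

## 6. Proof of the resolution

Put $E_j=\frac83\kappa_j^3$. By Fubini's theorem,
$$\int_{|v|>2}\langle h\rangle_t\,dv=\int h\,\omega_t\,dx,\qquad\omega_t(x)=\big|\{y\in[0,1]:|x-y\sqrt t|>2t\}\big| .$$
Here $\omega_t=1$ for $|x|>2t+\sqrt t$, and $\omega_t=0$ for $|x|<2t-\sqrt t$.

**Step 1: all the energy is accounted for.** Let $t_n\to\infty$, and take $x_j$ from Lemma 4.1. By a diagonal extraction, we may assume the following for every $j$.

- The functions $q(x_j(t_n)+\cdot\,,t_n)$ converge to some $\tilde q_j$, locally uniformly and weakly in $H^1_{\rm loc}$.
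- The translated measures $\mathfrak e\,dx$ converge vaguely to a measure $\mathfrak m_j$. By lower semicontinuity, $\mathfrak m_j$ dominates the energy density of $\tilde q_j$.
- The translated eigenfunctions converge locally uniformly.

By the exponential bound in Lemma 4.1, the last limit is a normalized eigenfunction for $\tilde q_j$, with eigenvalue $\lambda_j$ and center of mass $0$. Lemma 4.2 gives
$$\mathfrak m_j(\mathbb R)\ge E(\tilde q_j)\ge E_j .$$
Proposition 5.4 and Fatou's lemma give $\liminf_n\int\mathfrak e\,\omega_{t_n}\,dx\ge\int\mathcal E\,dv$.

The speeds $2\lambda_j$ are distinct and lie in $(-2,2)$. So for large $t$, any finitely many bounded windows around the $x_j(t)$ are disjoint and lie in $\{\omega_t=0\}$. Using (a), we conclude that
$$\sum_j\mathfrak m_j(\mathbb R)+\limsup_n\int\mathfrak e\,\omega_{t_n}\,dx\le E=\sum_jE_j+\int\mathcal E\,dv .$$
All the preceding inequalities are therefore equalities.

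By Lemma 4.2, $\tilde q_j=e^{i\alpha}S_{\lambda_j}$ for some $\alpha$. The energy densities converge without loss, so the convergence to $\tilde q_j$ is strong in $H^1_{\rm loc}$. Lemmas 4.1 and 4.2 also give $x_j'(t_n)\to2\lambda_j$.

The sequence $t_n$ was arbitrary. So (b) holds, with $\alpha_j(t)$ chosen to minimize the $L^2(-1,1)$ distance to $S_{\lambda_j}$.

Also, $(\mathcal E-\langle\mathfrak e\rangle_t)_+\to0$ in $L^1$ by dominated convergence. Since the integrals over $\{|v|>2\}$ converge, we get
$$\langle\mathfrak e\rangle_t\to\mathcal E\ \text{ in }L^1(\{|v|>2\}),\qquad\int(1-\omega_t)\,\mathfrak e\,dx\to\sum_jE_j .\tag{6.1}$$

**Step 2: away from the solitons.** By (6.1), every sequence of times tending to infinity has a subsequence along which $\langle\mathfrak e\rangle_t\to\mathcal E$ a.e. on $\{|v|>2\}$. Along it, $\langle|\mathcal G[q]-\mathcal R|^2\rangle_t\to0$ a.e. there, by Proposition 5.4. By (5.9), these functions are dominated by
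$$C\langle\mathfrak e\rangle_t(v)+C\int_0^1\mathcal E(v+y/\sqrt t)\,dy,$$
which converges in $L^1(\{|v|>2\})$. Hence
$$\int\omega_t\,|\mathcal G[q]-\mathcal R|^2\,dx\to0 .$$
Since $\mathcal E$ is integrable and vanishes on $[-2,2]$, we also have $\int(1-\omega_t)|\mathcal R|^2\,dx\to0$.

Fix a finite $J\le N$ and $R>0$. Let $I_j=[x_j(t)-R,\,x_j(t)+R]$ and $\Omega=\mathbb R\setminus\bigcup_{j\le J}I_j$. By (b) and (6.1),
$$\int_\Omega(1-\omega_t)\,\mathfrak e\,dx\to\delta(J,R):=\sum_{j>J}E_j+\sum_{j\le J}\int_{|x|>R}2\kappa_j^4\operatorname{sech}^4(\kappa_jx)\,dx .\tag{6.2}$$
Combining these limits with (5.9) gives
$$\limsup_{t\to\infty}\int_\Omega|\mathcal G[q]-\mathcal R|^2\,dx\le C\,\delta(J,R),\tag{6.3}$$
with $C$ independent of $J$ and $R$.

**Step 3: factorization.** Let $\Pi=\prod_{j\le J}S_{\lambda_j}(\cdot-x_j(t))$. Take $R$ so large that $|\Pi|\ge\frac12$ on $\Omega$.

Let $I_j^+$ be the $1$-neighborhood of $I_j$. Let $\chi_j$ be a translate of a fixed smooth cutoff, equal to $1$ on $I_j$ and supported in $I_j^+$. On $I_j^+$, the other factors of $\Pi$ converge in $C^1$ to unimodular constants. So by (b) there are unimodular $c_j(t)$ with
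$$\|q-c_j\Pi\|_{H^1(I_j^+)}\to0 .$$
For large $t$, define
$$q^{\rm rad}=\sum_{j\le J}\chi_jc_j+\Big(1-\sum_{j\le J}\chi_j\Big)\frac q\Pi ,$$
where the second term is $0$ on the $I_j$. Then
$$q-q^{\rm rad}\Pi=\sum_{j\le J}\chi_j(q-c_j\Pi)\to0\quad\text{in }H^1(\mathbb R).$$

On each $I_j^+$ we have $q^{\rm rad}-c_j\to0$ in $H^1$, and $\mathcal R=0$. Elsewhere $q^{\rm rad}=q/\Pi$, and
$$|\mathcal G[q^{\rm rad}]-\mathcal G[q]|\le C\big((1-|\Pi|^2)(1+|q_x|)+|\Pi_x|\big).$$
For fixed $J$, the right side tends to $0$ in $L^2(\Omega)$ as $R\to\infty$, uniformly in $t$.

In view of (6.3), we can choose finite $J_m\nearrow N$, then $R_m$, and then times $T_m\nearrow\infty$, such that the construction with $(J_m,R_m)$ satisfies
$$\|q-q^{\rm rad}\Pi\|_{H^1}+\|\mathcal G[q^{\rm rad}]-\mathcal R\|_{L^2}\le1/m\qquad(t\ge T_m).$$
Use this construction for $T_m\le t<T_{m+1}$, and put $N(t)=J_m$ there. This proves the $H^1$ decomposition and (1.2).

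Finally, (1.2) shows that $|q^{\rm rad}|^2-1$ is bounded in $H^1$. By (5.9) and the integrability of $\mathcal E$, its $L^2$ norm on unit intervals tends to $0$ uniformly. Hence it tends to $0$ in $L^\infty$. This completes the proof of Theorem 1.1. ∎

**Proof of Corollary 1.2.** By (6.1), the image of $\omega_t\mathfrak e\,dx$ under $x\mapsto x/t$ converges weakly to $\mathcal E\,dv$. By (b) and (6.2), the image of $(1-\omega_t)\mathfrak e\,dx$ converges weakly to $\sum_jE_j\delta_{2\lambda_j}$. This is the first assertion.

If the energy is tight around $X(t)$, the limit measure is supported on at most one point. Hence $\mathcal E=0$ a.e. and $N\le1$. If $N=0$, then $E=0$ by (a), and $q$ is constant. If $N=1$, then $E=\frac83\kappa_1^3$, and $q_0$ is a soliton by Lemma 4.2. ∎

## References

[BGS] F. Béthuel, P. Gravejat, D. Smets, Asymptotic stability in the energy space for dark solitons of the Gross–Pitaevskii equation, *Ann. Sci. Éc. Norm. Supér.* 48 (2015).

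[CGPST] A. Carey, F. Gesztesy, D. Potapov, F. Sukochev, Y. Tomilov, A Jost–Pais-type reduction of Fredholm determinants and some applications, *Integral Equations Operator Theory* 79 (2014).

[Ch] X. Chen, Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS, arXiv:2608.02534.

[CJ] S. Cuccagna, R. Jenkins, On the asymptotic stability of $N$-soliton solutions of the defocusing nonlinear Schrödinger equation, *Comm. Math. Phys.* 343 (2016).

[DK] P. Deift, R. Killip, On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials, *Comm. Math. Phys.* 203 (1999).

[DLMF] *NIST Digital Library of Mathematical Functions*.

[DZ] P. Deift, X. Zhou, A steepest descent method for oscillatory Riemann–Hilbert problems, *Ann. of Math.* 137 (1993).

[ELS] B. Eichinger, M. Lukić, B. Simanek, An approach to universality using Weyl $m$-functions, arXiv:2108.01629.

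[Ga] C. Gallo, The Cauchy problem for defocusing nonlinear Schrödinger equations with non-vanishing initial data at infinity, *Comm. Partial Differential Equations* 33 (2008).

[Ge] P. Gérard, The Gross–Pitaevskii equation in the energy space, *Contemp. Math.* 473 (2008).

[GGM] L. Gassot, P. Gérard, P. D. Miller, A proof of the soliton resolution conjecture for the Benjamin–Ono equation, arXiv:2601.10488.

[GS] P. Gravejat, D. Smets, Asymptotic stability of the black soliton for the Gross–Pitaevskii equation, *Proc. Lond. Math. Soc.* 111 (2015).

[HM] J. Holmer, N. Malik, Direct virial estimates and asymptotic stability of gray solitons, arXiv:2611.40174.

[I] A. R. Its, Asymptotics of solutions of the nonlinear Schrödinger equation and isomonodromic deformations of systems of linear differential equations, *Soviet Math. Dokl.* 24 (1981).

[KL] H. Koch, X. Liao, Conserved energies for the one dimensional Gross–Pitaevskii equation, *Adv. Math.* 377 (2021).

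[KM] M. Kowalczyk, Y. Martel, A new proof of a Liouville theorem for the one dimensional Gross–Pitaevskii equation, *C. R. Math.* 363 (2025).

[KS] R. Killip, B. Simon, Sum rules and spectral measures of Schrödinger operators with $L^2$ potentials, *Ann. of Math.* 170 (2009).

[LW] A. Laptev, T. Weidl, Sharp Lieb–Thirring inequalities in high dimensions, *Acta Math.* 184 (2000).

[V] A. H. Vartanian, Long-time asymptotics of solutions to the Cauchy problem for the defocusing nonlinear Schrödinger equation with finite-density initial data. II, *Math. Phys. Anal. Geom.* 5 (2002).

[WF1] Z. Wang, E. Fan, The defocusing NLS equation with nonzero background: large-time asymptotics in the solitonless region, arXiv:2108.09677.

[WF2] Z. Wang, E. Fan, The defocusing nonlinear Schrödinger equation with a nonzero background: Painlevé asymptotics in two transition regions, *Comm. Math. Phys.* 402 (2023).
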